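# The Bit and Round Complexity of Distributed Strongly Convex Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose $n$ machines minimize an average of smooth, strongly convex functions on $\mathbb R^d$ with condition number $\kappa$. We prove that, in high dimension, reaching high accuracy $\varepsilon$ takes
$$\Theta\big(d\,(n+\sqrt{n\kappa})\log(1/\varepsilon)\big)$$
broadcast bits. We also prove that $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds are necessary unless the communication is nearly quadratic in $d$. The lower bounds hold for all randomized protocols, with no linear-span, oracle or compressor assumption. They answer questions of Arjevani and Shamir (2015) and of Alistarh and Korhonen (2021).

## 1. Introduction

Compressed methods such as COLD and Dyna-COLD, of Zhang, You and Xie [1], converge linearly while sending few bits per iteration. The underlying question goes back to Tsitsiklis and Luo [2]: how few bits can *any* method send?

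### Model

There are $n\ge2$ machines. Machine $i$ holds a $1$-strongly convex function $f_i:\mathbb R^d\to\mathbb R$ with $\kappa$-Lipschitz gradient. We fix the scale by requiring $|\nabla f_i(0)|\le1$. Let $x^*$ minimize $f=\frac1n\sum_i f_i$.

The machines write bits on a public blackboard and share randomness. The transcript and the randomness determine who writes next. Each bit is an arbitrary measurable function of the writer's input, the transcript and the randomness. At the end, machine 1 outputs $\hat x$, which may also depend on its own input.

A protocol *solves the problem* if $|\hat x-x^*|\le\varepsilon$ with probability at least $2/3$ on every input. Its cost is the maximum number of bits written. In a *round*, every machine writes a self-delimiting message that depends only on its input, the randomness and earlier rounds.

This is the parameter-server model with a free downlink. The lower bounds therefore also hold when the downlink is charged.

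### Results

Assume $0<\varepsilon\le(10n\kappa)^{-2}$ and put $N_0=n\kappa\log(1/\varepsilon)$. Below, $a$ and $\kappa_0$ are sufficiently large absolute constants.

**Theorem 1 (bits).** If $d\ge N_0^a$, the minimum cost of solving the problem is
$$\Theta\big(d\,(n+\sqrt{n\kappa})\log(1/\varepsilon)\big).$$
The lower bound holds already for quadratics. The upper bound holds in every dimension.

**Theorem 2 (rounds).** Let $\kappa\ge\kappa_0$ and $d\ge N_0^a$. Every protocol that solves the problem with at most $d^2/N_0^a$ bits needs $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds.

This is the round count of accelerated gradient descent.

**Theorem 3 (networks).** Let $\kappa\ge\kappa_0$ and $d\ge N_0^a$. Suppose $n\ge3$ machines form a path whose links carry $B\le d^2/N_0^a$ bits per step in each direction. Every algorithm that solves the problem at a designated node needs
$$\Omega\big((n+d/B)\sqrt\kappa\log(1/\varepsilon)\big)$$
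steps.

The path has spectral gap $\rho=\Theta(n^{-2})$, so the first term is $\sqrt{\kappa/\rho}\,\log(1/\varepsilon)$.

### Previous results

*Unrestricted protocols.* Tsitsiklis and Luo [2] proved a lower bound of order $d\log(1/\varepsilon)$ for two machines. Alistarh and Korhonen [3] obtained order $nd\log(1/\varepsilon)$ at high accuracy for point-to-point communication. They left open both the dependence on $\kappa$ and the complexity in the broadcast model. Bounds of order $d^2$ are known for exact linear systems and multiplicative-error regression, without control of the condition number [4]. To my knowledge, no lower bound growing polynomially in $\kappa$ was known for the problem above.

*Restricted algorithms.* Arjevani and Shamir [5] proved the round bound of Theorem 2 under a span assumption. Without that assumption they treated one round, and they posed the multi-round case as an open problem. Scaman et al. [6] proved the $\sqrt{\kappa/\rho}\log(1/\varepsilon)$ bound under a span assumption. The lower bounds of He, Huang and Yuan [7] concern linear-spanning algorithms with adversarially chosen compressors. Woodworth and Srebro [8] bound oracle calls, which does not constrain machines that know their whole input.

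*Upper bounds.* The analysis of ADIANA in [7], with random sparsification, gives $\tilde O(d(n+\sqrt{n\kappa})\log(1/\varepsilon))$ transmitted real numbers. Our upper bound reaches this order in bits with no extra logarithms. The main contribution is the lower bounds.

*Scope.* The exponent $a$ is not optimized. Some hypothesis on the dimension is necessary, because a quadratic can be sent in one round with about $d^2$ numbers.

### Idea of the proof

The hard minimizer is a geometric series in a chain of nearly orthogonal vectors. Each link is obtained by applying one machine's matrix to vectors produced by the others. All links lie in the same $\mathbb R^d$ and reuse the same matrices.

We measure knowledge of a link by its mass in a small, publicly known subspace. Up to a small error, this mass cannot grow from one link to the next. Newly learned mass loses a constant fraction unless the machine concerned writes $\Omega(d)$ bits. Knowledge therefore advances by $O(1)$ links per $nd$ bits.

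The argument draws on pointer chasing [9], the structured/pseudorandom decompositions used in lifting [10], rotation invariance in query lower bounds [11], and sample compression [12].

## 2. The hard instance and preliminaries

Let $n$ divide $d$ and fix a unit vector $b$. Let $P_1,\dots,P_n$ be independent, uniformly random orthogonal projections of rank $d/n$. Set
$$f_i(x)=\tfrac{\kappa-1}{2}|P_ix|^2+\tfrac12|x-b|^2. \tag{1}$$
Then $x^*=(I+\sigma A)^{-1}b$, where
$$A=\frac n{n-1}\sum_iP_i,\qquad \sigma=\frac{(\kappa-1)(n-1)}{n^2}.$$

An *epoch* is either a round, or a *short epoch*: an arbitrarily interactive segment of at most $\delta nd/2$ bits. The type of each epoch is fixed in advance. The absolute constant $\delta\in(0,1)$ is chosen in Lemma 8.

**Theorem 4.** There are absolute constants $\sigma_0,a_0$ with the following property. Let $\sigma\ge\sigma_0$, $R\ge1$, $N=\lceil\kappa\rceil+R$ and $d\ge N^{a_0}$. Consider a deterministic protocol with $R$ epochs and $C\le d^2/N^{a_0}$ bits. On instance (1), with probability at least $0.9$,
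$$|x^*|\le3\sigma^{-1/4}\qquad\text{and}\qquad|\hat x-x^*|\ge10^{-3}\sigma^{-1/4}e^{-40R/\sqrt\sigma}.$$

The proof occupies Sections 2–5.

### Conventions

Note that $n,\sigma,R\le N$. Put
$$L=N^2,\qquad \eta=N^{-a_0/2},\qquad \lambda=\frac1{\eta d}.$$
Thus $d\ge\eta^{-2}$, $C\le\eta^2d^2$ and $\lambda\le\eta$.

For random scalars, vectors or matrices, write $X\approx X'$ if $\mathbb E|X-X'|\le N^{O(1)}\sqrt\eta$. Matrices carry the operator norm. Write $X\lesssim X'$ if $\mathbb E(X-X')_+\le N^{O(1)}\sqrt\eta$.

Every exponent $O(1)$ is absolute and independent of $a_0$. These relations survive summing $N^{O(1)}$ terms and multiplying by quantities bounded by $N^{O(1)}$. We nest such operations only a bounded number of times. We choose $a_0$ last, so the errors can be made smaller than any fixed power of $1/N$.

For a subspace $V$, let $Q_V$ be the orthogonal projection onto $V$, and let $Q_V^\perp=I-Q_V$. Define $H_i=(nP_i-I)/\sqrt{n-1}$. Then
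$$\|H_i\|\le\sqrt n,\qquad H_i^2=I+\frac{n-2}{\sqrt{n-1}}H_i,\qquad A=\frac n{n-1}I+\frac{\sum_iH_i}{\sqrt{n-1}}. \tag{2}$$

### Three standard facts

**Rectangles.** Start with independent inputs. Reveal a sequence of values, each a function of the earlier values and of one input. Given these values, the inputs remain independent. In particular, the inputs producing a given transcript form a product set.

**Concentration** [13, Theorem 5.17]. If $F$ is $\Lambda$-Lipschitz on $SO(D)$ in Frobenius norm, then under Haar measure
$$\Pr[F\ge\mathbb EF+s]\le e^{-(D-2)s^2/(24\Lambda^2)}.$$
For $m$ nonnegative such functions, a union bound and integration give
$$\mathbb E\max_jF_j^2\le2\max_j\mathbb EF_j^2+O\big(\Lambda^2(1+\log m)/D\big). \tag{3}$$

**Queries.** Suppose $P=P_i$ is known on an invariant subspace $K$ of dimension $2s$, has rank $s$ there, and is conditionally uniform on $K^\perp$. Assume $s\le d/(4n)$. Initially $K=\{0\}$.

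A *query* at a unit vector $y\perp K$ reveals
$$Py=\alpha y+\sqrt{\alpha(1-\alpha)}\,z .$$
Rotation invariance gives the following.

- The vector $z$ is uniform on the unit sphere of $(K+\mathbb Ry)^\perp$. Hence $\mathbb Ezz^\top\preceq 2I/d$.
- The number $\alpha$ has the Beta distribution with parameters $\frac12(d/n-s)$ and $\frac12(d-d/n-s)$. Hence $\mathbb E\alpha\le\frac12$ and $\mathbb E(\alpha-1/n)^2=O(1/d+s^2/d^2)$.
- The plane spanned by $y,z$ is invariant. On it, $P=pp^\top$ with $p=\sqrt\alpha\,y+\sqrt{1-\alpha}\,z$.
- After adding this plane to $K$, the projection is again uniform on $K^\perp$.

For $s\le2L$ it follows that
$$\mathbb E|H_iy-z|^2+\mathbb E\Big|p-\frac{y+\sqrt{n-1}\,z}{\sqrt n}\Big|^2\le\frac{N^{O(1)}}d, \tag{4}$$
because both differences have norm at most $N^{O(1)}|\alpha-1/n|$. For all $s\le d/(4n)$, concentration and $\mathbb E|Py|\le1/\sqrt2$ give an absolute $c_1>0$ with
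$$\Pr[|Py|>0.8]\le e^{-c_1d}. \tag{5}$$

To query an arbitrary vector $u$, we query the normalization of $Q_K^\perp u$. If this vector is zero, we query any unit vector in $K^\perp$. All such choices are made measurably.

## 3. The hidden chain

The following exploration is used only in the analysis. It does not depend on the protocol.

Set $u_0^i=b$. At level $t=0,\dots,L-1$, query each $P_i$ first at $u_t^i$ and then at $A^tb$. Let $z_{t+1}^i$ be the vector $z$ produced by the first query, and define
$$u_{t+1}^i=\frac1{\sqrt{n-1}}\sum_{j\ne i}z_{t+1}^j,\qquad w_{t+1}=\frac1{\sqrt{n-1}}\sum_jz_{t+1}^j .$$
Also put $w_0=\frac n{n-1}b$.

Let $\mathcal F_t$ be generated by the answers at levels below $t$. Let $K_t^i$ be the subspace on which $P_i$ is then known. Both $u_t^i$ and $A^tb$ are $\mathcal F_t$-measurable, so the queries are well defined.

**Lemma 5.** Vectors $z,z'$ produced by distinct queries satisfy $\langle z,z'\rangle\approx0$. Moreover,
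$$H_iu_t^i\approx z_{t+1}^i\quad(0\le t<L),$$
$$Ab\approx w_0+w_1,\qquad Aw_t\approx w_{t+1}+2w_t+w_{t-1}\quad(1\le t<L).$$

*Proof.* Given the earlier queries, the later of $z,z'$ has second moment at most $2I/d$. This proves the first claim and gives $|u_t^i|\approx1$.

Let $t\ge1$ and $j\ne i$. Given $\mathcal F_{t-1}$, the vector $z_t^j$ is independent of $K_t^i$, which has dimension at most $4L$. So $Q_{K_t^i}u_t^i\approx0$, and the unit vector actually queried is $\approx u_t^i$. For $t=0$ it equals $b$. Now (4) gives the second claim.

Since $w_t=u_t^i+z_t^i/\sqrt{n-1}$ and $z_t^i\approx H_iu_{t-1}^i$, equation (2) gives
$$H_iw_t\approx z_{t+1}^i+\frac{n-2}{n-1}z_t^i+\frac{u_{t-1}^i}{\sqrt{n-1}}.$$
Sum over $i$, and use $\sum_iu_{t-1}^i=(n-1)w_{t-1}$ and the formula for $A$ in (2). The claim for $Ab$ follows in the same way from $H_ib\approx z_1^i$. ∎

We need an exact recurrence to handle exponentially small errors. Define
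$$\bar w_0=w_0,\qquad \bar w_1=Ab-w_0,\qquad \bar w_{t+1}=(A-2I)\bar w_t-\bar w_{t-1}.$$
The vector $\bar w_t$ lies in $\operatorname{span}(b,\dots,A^tb)$ and is $\mathcal F_t$-measurable.

**Lemma 6.** With probability at least $0.99$, we have $|\bar w_t-w_t|\le L^{-3}$ for all $t\le L$.

*Proof.* Let
$$\tilde A=\frac n{n-1}\sum_iP_iQ_{K_L^i}=\frac n{n-1}\sum_{\rm queries}pp^\top\succeq0 .$$
By (4),
$$\tilde A\approx\frac1{n-1}\sum_{\rm queries}(y+\sqrt{n-1}\,z)(y+\sqrt{n-1}\,z)^\top .$$
For every unit vector $x$,
$$\langle x,y+\sqrt{n-1}\,z\rangle^2\le2\big(\langle x,y\rangle^2+\langle x,z\rangle^2\big)+2(n-2)\langle x,z\rangle^2 .$$
The vectors $y,z$ belonging to one machine are orthonormal, and $\|\sum zz^\top\|\approx1$ by Lemma 5. Hence
$$\|\tilde A\|\lesssim\frac{2n+2(n-2)}{n-1}=4 .$$

For $t<L$, both $w_t$ and $\bar w_t$ lie in every $K_L^i$, so $A$ and $\tilde A$ agree on them. Thus $D_t=\bar w_t-w_t$ satisfies
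$$D_0=0,\qquad D_1=e_0,\qquad D_{t+1}=(\tilde A-2I)D_t-D_{t-1}+e_t,$$
where each $e_t\approx0$ by Lemma 5. Therefore
$$D_t=\sum_{s<t}U_{t-1-s}(\tilde A/2-I)\,e_s,$$
where $U_k$ is the Chebyshev polynomial of the second kind. For $k<L$ and $|x|\le1+L^{-2}$ we have $|U_k(x)|\le(k+1)e^{k\sqrt2/L}\le5L$. Markov's inequality, applied to $(\|\tilde A\|-4)_+$ and to the $|e_s|$, completes the proof. ∎

## 4. How fast a protocol can learn the chain

### 4.1 The progress measure

Let $\Pi_r$ be the transcript after $r$ epochs. For $1\le t\le L$ put
$$\Sigma_t(r)=\sum_j\mathbb E\big[z_t^j(z_t^j)^\top\mid\mathcal F_{t-1},\Pi_r\big].$$
Let $V_t(r)$ be spanned by all eigenvectors of $\Sigma_t(0),\dots,\Sigma_t(r)$ with eigenvalue greater than $\lambda$. These subspaces increase with $r$. Since $\Sigma_t(0)\preceq2nI/d$ and $\operatorname{tr}\Sigma_t(r)=n$,
$$V_t(0)=\{0\},\qquad \dim V_t(r)\le N^2\eta d,\qquad Q_{V_t(r)}^\perp\Sigma_t(r)Q_{V_t(r)}^\perp\preceq\lambda I .$$
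Define
$$m_t^j(r)=|Q_{V_t(r)}z_t^j|^2,\qquad \Phi_t(r)=\frac1n\sum_j\mathbb E\,m_t^j(r).$$

For fixed $t$ and $i$, split $u_t^i$ as
$$g_r=Q_{V_t(r)}u_t^i,\qquad v_r=u_t^i-g_r .$$
The inputs are independent given $(\mathcal F_{t-1},\Pi_r)$. So Cauchy–Schwarz gives
$$\mathbb E\big[v_rv_r^\top\mid\mathcal F_{t-1},\Pi_r,P_i\big]\preceq\lambda I. \tag{6}$$
For $j\ne l$, the same independence gives $\mathbb E\langle Q_{V_t(r)}^\perp z_t^j,z_t^l\rangle^2\le\lambda$. Together with $\langle z_t^j,z_t^l\rangle\approx0$, this shows that the cross terms in $|g_r|^2$ are $\approx0$. Hence
$$|g_r|^2\approx\frac1{n-1}\sum_{j\ne i}m_t^j(r). \tag{7}$$

### 4.2 One machine and one link

Fix $1\le t<L$ and $i$. Throughout this subsection, condition on $\mathcal F_{t-1}$ and on machine $i$'s answers at level $t-1$. All estimates are uniform in the conditioned values.

Write $P=P_i$, $H=H_i$, $K=K_t^i$ and $Y=(P_j)_{j\ne i}$. Then $P$ is known on $K$, uniform on $K^\perp$, and independent of $Y$. All remaining information in $\mathcal F_t$ is a function of $Y$. In particular, $g_r$, $v_r$ and $V_{t+1}(r)$ are functions of $(Y,\Pi_r)$.

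**Lemma 7.** Let $\Pi$ take at most $2^{C+1}$ values, each on a product set in $(P,Y)$. Let a vector $v$ and a subspace $V$ be functions of $(Y,\Pi)$ with
$$|v|^2\le n,\qquad \mathbb E[vv^\top\mid\Pi]\preceq\lambda I,\qquad\dim V\le N^2\eta d .$$
Then $Q_VHv\approx0$.

*Proof.* For each value $\pi$ of positive probability, let $\nu_\pi$ be the law of $Y$ given $\Pi=\pi$. Define, for every possible $P$,
$$F_\pi(P)=\Big(\mathbb E_{Y\sim\nu_\pi}\big|Q_{V(Y,\pi)}Hv(Y,\pi)\big|^2\Big)^{1/2}.$$
By the product structure,
$$\mathbb E|Q_VHv|^2=\mathbb EF_\Pi(P)^2\le\mathbb E\max_\pi F_\pi(P)^2 .$$

For fixed $v$ and $V$, write $v=Q_Kv+|Q_K^\perp v|\,y$ and apply (4) to $y$. Averaging over $\nu_\pi$ gives
$$\mathbb EF_\pi^2\le3n\lambda\dim K+3n\,\frac{N^{O(1)}+2N^2\eta d}{d}\le N^{O(1)}\eta .$$

The function $F_\pi$ is $\sqrt\lambda$-Lipschitz in $H$ in Frobenius norm. Write $P|_{K^\perp}=OP_0O^\top$ with $O$ Haar distributed in $SO(K^\perp)$. Then $F_\pi$ is $3\sqrt{n\lambda}$-Lipschitz in $O$. By (3),
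$$\mathbb E\max_\pi F_\pi^2\le N^{O(1)}\eta+O\big(n\lambda(C+2)/d\big)\le N^{O(1)}\eta .\qquad∎$$

By (6), Lemma 7 applies to $v_r$ and $\Pi_r$. Taking $V=\operatorname{span}(v_{r'})$ gives $\langle v_{r'},Hv_r\rangle\approx0$ for $r'\le r$. By symmetry this holds for all $r,r'$. Since $g_r=v_0-v_r$, we get $\langle g_{r'},Hg_r\rangle\approx0$. Using (2) and $nP=I+\sqrt{n-1}\,H$, we obtain
$$|Hg_r|^2\approx|g_r|^2,\qquad n\langle Pg_r,g_{r'}\rangle\approx\langle g_r,g_{r'}\rangle. \tag{8}$$

Call machine $i$ *light* in a short epoch if it writes at most $\delta d$ bits during that epoch. The next lemma says that a light machine cannot reveal a new direction close to the range of $P$.

**Lemma 8.** Let epoch $r$ be short. Let $W$ be a subspace determined by $(Y,\Pi_r)$, with $\dim W\le\delta d$. There is a $P$-invariant subspace $S$, determined by $(P,\Pi_{r-1})$, with $\dim S\le4L+O(\eta^2d)$, such that the following holds except with probability $2/d$: if machine $i$ is light, then
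$$|PQ_S^\perp w|\le0.9\,|Q_S^\perp w|\qquad\text{for all }w\in W. \tag{9}$$

*Proof.* Choose $\delta$ so that $42^\delta\le e^{c_1/4}$. Put $k=\lceil c_2\eta^2d\rceil$ for a large absolute constant $c_2$.

For every value $\pi$ of $\Pi_{r-1}$ with positive probability, draw samples $Y_{\pi,1},\dots,Y_{\pi,d^2}$ from the law of $Y$ given $\Pi_{r-1}=\pi$. Draw all samples independently of each other and of $(P,Y)$.

Start with $S=K$. In trial $j=1,\dots,d^2$, run epoch $r$ from the actual transcript $\pi=\Pi_{r-1}$, on inputs $(P,Y_{\pi,j})$. This produces a subspace $W_j$. Call the trial a *mistake* if machine $i$ is light and (9) fails for the current $S$ and $W_j$.

Fix a $0.1$-net of the unit sphere of $Q_S^\perp W_j$, depending only on that subspace, with at most $21^{\delta d}$ points. At a mistake, some net point $y$ has $|Py|>0.8$. Add $y$ and $Py$ to $S$. Stop updating after $k$ mistakes.

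We bound the probability of making $k$ mistakes. Condition on the samples. Describe the first $k$ mistakes by $\pi$ and, for each mistake, by three items:

- the trial number;
- the string of at most $\delta d$ bits written by machine $i$;
- the index of the net point.

A fixed description determines the relevant $W_j$ without reference to $P$. It therefore defines $k$ adaptive queries to $P$. By (5), the probability that all of them have $|Py|>0.8$ is at most $e^{-c_1dk}$. A union bound shows that $k$ mistakes occur with probability at most
$$2^{C+1}\big(2d^2\,42^{\delta d}e^{-c_1d}\big)^k\le2^{C+1}e^{-c_1dk/2}\le1/d .$$

Consequently some trial $j$ is a mistake with probability at most $k/d^2+1/d\le2/d$. Take $S$ as it stands before this trial. Given $P$, $\Pi_{r-1}$ and the earlier samples, the $j$-th sample has the same law as the true $Y$. So the same failure bound holds for $Y$. Finally, fix the samples by averaging. ∎

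**Lemma 9.** If epoch $r$ is a round, then $|Q_{V_{t+1}(r)}Hu_t^i|^2\lesssim|g_{r-1}|^2$. If it is short, then
$$|Q_{V_{t+1}(r)}Hu_t^i|^2\lesssim|g_r|^2-\tfrac1{10}\mathbf 1_{\{i\text{ light}\}}\big(|g_r|^2-|g_{r-1}|^2\big).$$

*Proof.* Write $V=V_{t+1}(r)$.

*A round.* Let $\Pi$ consist of $\Pi_{r-1}$ and machine $i$'s message in round $r$. Then $\Pi_r$, and hence $V$, is a function of $(Y,\Pi)$. Since $\Pi$ is a function of $(P,\Pi_{r-1})$, equation (6) lets us apply Lemma 7 to $v_{r-1}$. Thus
$$|Q_VHu_t^i|^2\lesssim|Hg_{r-1}|^2\approx|g_{r-1}|^2 .$$

*A short epoch.* Put $e=Q_V^\perp Hg_r$. By Lemma 7 and (8),
$$|Q_VHu_t^i|^2\approx|Q_VHg_r|^2\approx|g_r|^2-|e|^2. \tag{10}$$
Apply Lemma 8 to $W=V+\mathbb Rg_r$. Write $Q=Q_S^\perp$, which commutes with $P$. The vector
$$w=g_r+\sqrt{n-1}\,Q_VHg_r=nPg_r-\sqrt{n-1}\,e$$
lies in $W$. When (9) holds,
$$|PQw|\le2.1\,|(I-P)Qw|\le2.1\sqrt{n-1}\,|e| .$$
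Since $nPQg_r=PQw+\sqrt{n-1}\,PQe$, it follows that
$$n|PQg_r|^2\le10|e|^2. \tag{11}$$

Let $\Delta=g_r-g_{r-1}=v_{r-1}-v_r$. The subspace $S$ is determined by $(P,\Pi_{r-1})$, and hence also by $(P,\Pi_r)$. Applying (6) at both times gives $\mathbb E|Q_S\Delta|^2\le4\lambda(4L+O(\eta^2d))$. So $Q\Delta\approx\Delta$. By (8),
$$n|PQg_r|^2\ge2n\langle Pg_r,Q\Delta\rangle-n\langle P\Delta,\Delta\rangle\approx2\langle g_r,\Delta\rangle-|\Delta|^2=|g_r|^2-|g_{r-1}|^2 .$$
Combine this with (10) and (11). The exceptional event contributes at most $N^{O(1)}/d$ to the expected error. ∎

### 4.3 All machines

We now remove the conditioning.

**Proposition 10.** For $1\le t\le L$ and $0\le r\le R$,
$$\Phi_t(r)\le2^r(39/40)^{t-1}+N^{O(1)}\sqrt\eta .$$

*Proof.* We claim that, for some $\xi=N^{O(1)}\sqrt\eta$ and all $r\ge1$ and $t<L$,
$$\Phi_{t+1}(r)\le\tfrac{19}{20}\Phi_t(r)+\tfrac1{20}\Phi_t(r-1)+\xi. \tag{12}$$
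By Lemma 5, the left sides in Lemma 9 are $\approx m_{t+1}^i(r)$. Substitute (7) on the right sides and average over $i$.

For a round this gives $\Phi_{t+1}(r)\le\Phi_t(r-1)+\xi$. This implies (12), because $\Phi_t$ is nondecreasing in $r$.

In a short epoch, at most $(n-1)/2$ machines fail to be light. So for each $j$, at least $(n-1)/2$ machines $i\ne j$ are light. Since $m_t^j(r)\ge m_t^j(r-1)$, the subtracted term is at least
$$\frac1{20n}\sum_j\big(m_t^j(r)-m_t^j(r-1)\big).$$
This proves (12).

Finally, $\Phi_t(0)=0$ and $\Phi_1(r)\le1$. Induction on $t$ gives $\Phi_t(r)\le2^r(39/40)^{t-1}+(t-1)\xi$. ∎

## 5. Proof of Theorem 4

Define $q\in(0,1)$ by $q+q^{-1}=2+1/\sigma$. Then $e^{-1/\sqrt\sigma}\le q\le e^{-1/(2\sqrt\sigma)}$. Put
$$k=\lceil\sqrt\sigma\rceil,\qquad T=40R+k .$$
For large $\sigma_0$ we have $T+k\le L/2$.

**Step 1: an exact formula for the error.** For $0\le t<L$ let
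$$h_t=(A+I/\sigma)^{-1}(\bar w_{t+1}+q\bar w_t).$$
The definition of $\bar w_t$ gives
$$b=h_0+\theta x^*,\qquad \bar w_t=h_t+h_{t-1}/q\quad(t\ge1), \tag{13}$$
where $\theta=1+\frac n{n-1}(1-q)\sigma$. Since $(1-q)\sigma=\sqrt{q\sigma}$, we have $0.9\sqrt\sigma\le\theta\le3\sqrt\sigma$.

Define $\hat h_0=b-\theta\hat x$ and $\hat h_t=\bar w_t-\hat h_{t-1}/q$. Then $\hat h_T$ is determined by $(\mathcal F_T,\Pi_R,P_1)$, and
$$|\hat x-x^*|=q^T|\hat h_T-h_T|/\theta. \tag{14}$$

**Step 2: $h_T$ correlates with the next $k$ links.** By Lemmas 5 and 6, there is an event of probability at least $0.98$ on which the conclusion of Lemma 6 holds and, for all $1\le s,t\le L$,
$$\langle w_s,w_t\rangle=\tfrac n{n-1}\mathbf 1_{s=t}\pm L^{-3},\qquad \langle w_s,u_t^1\rangle=\mathbf 1_{s=t}\pm L^{-3},\qquad \langle u_s^1,u_t^1\rangle=\mathbf 1_{s=t}\pm L^{-3}.$$
On this event $|h_{L-1}|\le4\sigma$. Unrolling (13) gives, for $t\le L/2$,
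$$\Big|h_t+\sum_{s=1}^{L-1-t}(-q)^sw_{t+s}\Big|\le L^{-2}+4\sigma q^{L/2-1}\le0.01 .$$
We have $\sum_{s\ge1}q^{2s}\le\sqrt\sigma$ and $q^k\ge e^{-2}$. Therefore
$$|h_0|,|h_T|\le2\sigma^{1/4},\qquad |\langle h_T,u_{T+s}^1\rangle|\ge0.1\quad(1\le s\le k). \tag{15}$$
In particular, (13) gives $|x^*|\le3\sigma^{-1/4}$.

**Step 3: the estimate does not correlate with them.** Let $\tilde h=\hat h_T$ if $|\hat h_T|\le3\sigma^{1/4}$, and let $\tilde h=0$ otherwise. For $t>T$, the vector $\tilde h$ is determined by $(\mathcal F_{t-1},\Pi_R,P_1)$. Split $u_t^1=g_R+v_R$. By (6), (7) and Proposition 10,
$$\mathbb E\langle\tilde h,u_t^1\rangle^2\le18\sqrt\sigma\big(\mathbb E|g_R|^2+\lambda\big)\le36\sqrt\sigma\,e^{-k/40}+N^{O(1)}\sqrt\eta .$$
For large $\sigma_0$ and $a_0$, the sum over $T<t\le T+k$ is at most $10^{-4}$. So with probability at least $0.96$,
$$|\langle\tilde h,u_{T+s}^1\rangle|\le0.05\quad(1\le s\le k). \tag{16}$$

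**Step 4: conclusion.** Suppose both events hold and $|\hat h_T-h_T|\le\sigma^{1/4}/40$. Then $\tilde h=\hat h_T$. The Gram matrix of $u_{T+1}^1,\dots,u_{T+k}^1$ has norm at most $2$. So (15) and (16) give
$$\frac k{400}\le\sum_{s=1}^k\langle\hat h_T-h_T,u_{T+s}^1\rangle^2\le2|\hat h_T-h_T|^2\le\frac{\sqrt\sigma}{800},$$
a contradiction. By (14), with probability at least $0.9$,
$$|\hat x-x^*|\ge\frac{e^{-2}e^{-40R/\sqrt\sigma}\,\sigma^{1/4}}{120\sqrt\sigma}\ge10^{-3}\sigma^{-1/4}e^{-40R/\sqrt\sigma}.\qquad∎$$

## 6. The lower bounds in Theorems 1–3

For any input distribution, we can fix a protocol's randomness while keeping its average success probability at least $2/3$. We may also assume that the number of machines divides $d$, by leaving a few coordinates unused.

Suppose $\sigma\ge\sigma_0$, and set
$$R=\big\lfloor\tfrac1{100}\sqrt\sigma\log(1/\varepsilon)\big\rfloor .$$
Then $R\ge1$ and $N\le N_0$. Since $\sqrt\varepsilon\le1/\sigma$, the error in Theorem 4 is at least $10^{-3}\sigma^{-1/4}\varepsilon^{0.4}>\varepsilon$. We conclude:

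> $(*)$ No protocol with $R$ epochs and at most $d^2/N_0^{a_0}$ bits solves the instances (1).

**Theorem 1.** A protocol with at most $R\lfloor\delta nd/2\rfloor$ bits splits into $R$ short epochs. For large $a$ it also meets the bit bound in $(*)$. So the cost is $\Omega(ndR)=\Omega(d\sqrt{n\kappa}\log(1/\varepsilon))$. This is the claimed order when $\sigma\ge\sigma_0$.

If $\sigma<\sigma_0$, then $\kappa=O(n)$, and a packing argument as in [2, 3] suffices. Take $f_i=\frac12|x-b_i|^2$ with $b_1=0$. Choose the other $m=n-1$ centers independently and uniformly from a $3n\varepsilon$-separated subset of the unit ball of size $M\ge(3n\varepsilon)^{-d}\ge\varepsilon^{-d/2}$.

The output is constant on the product set $Z$ of each transcript. It cannot be correct on two inputs that differ in exactly one center. So it is correct on at most $|Z|^{1-1/m}$ inputs of $Z$. By concavity, a $C$-bit protocol succeeds with probability at most $2^{C/m}/M$. Hence $C=\Omega(nd\log(1/\varepsilon))$. ∎

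**Theorem 2.** Let two parties hold projections $P_1,P_2$ of rank $d/2$, and put $\ell=\lfloor n/2\rfloor$. In (1), give $P_1$ to $\ell$ machines including machine 1, give $P_2$ to another $\ell$ machines, and give the zero projection to any remaining machine.

The average objective is the two-machine instance with $\kappa'-1=2\ell(\kappa-1)/n$. Its parameter is $\sigma'=(\kappa'-1)/4=\Theta(\kappa)$. The two parties can simulate the protocol round by round with the same number of bits. Apply $(*)$. ∎

**Theorem 3.** Use the same reduction with $\ell=\lfloor n/3\rfloor$. Put $P_1$ on the first $\ell$ nodes and $P_2$ on the last $\ell$ nodes. At least $\ell$ middle nodes have public inputs.

Divide time into phases of $\ell$ steps. At the start of a phase, each party knows the states of its own block and of the middle. Information from the opposite block cannot reach its block during the phase. So each party can compute everything its block sends to the middle in that phase. The parties exchange these messages in one round and then update the middle.

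Thus $\tau$ steps are simulated with $\lceil\tau/\ell\rceil$ rounds and $2B\tau$ bits. By symmetry, we may call the party that knows the output machine 1. Apply $(*)$ for two machines, once with rounds and once with short epochs. This gives $\tau>\ell R$ and $2B\tau>R\lfloor\delta d\rfloor$, where $R=\Theta(\sqrt\kappa\log(1/\varepsilon))$. ∎

**A streaming consequence.** The instances (1) are ridge regression problems. A $p$-pass streaming algorithm with $m$ bits of memory gives a two-party protocol with $2p$ rounds and at most $2pm$ bits. By Theorem 2 with $n=2$, memory $m\le d^2/N_0^{a+2}$ forces $\Omega(\sqrt\kappa\log(1/\varepsilon))$ passes.

## 7. The upper bound in Theorem 1

We apply innovation compression with a geometrically shrinking scale, as in [1], to a randomized primal–dual iteration of the Point-SAGA/RandProx type [14, 15]. Stochastic rounding with a variable-length code follows QSGD [16].

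Let $\psi_i=f_i-\frac12|\cdot|^2$, which is convex and $(\kappa-1)$-smooth. Set
$$\gamma=\frac1{n+\sqrt{n\kappa}},\qquad \beta=1-\frac\gamma{16},\qquad s_k^2=\frac{\kappa\beta^k}{16\gamma}.$$
All machines maintain vectors $x,g_1,\dots,g_n$, initially zero. Iteration $k=0,1,\dots$ is as follows.

1. Put $y=(x-\frac\gamma n\sum_jg_j)/(1+\gamma)$. Draw $i$ uniformly using the shared randomness.
2. Machine $i$ computes the innovation $\Delta$ defined by $g_i+\Delta=\nabla\psi_i(y-2\gamma\Delta)$. This is one proximal step.
3. It rounds each coordinate of $\Delta$, without bias, to an adjacent multiple of $s_k/\sqrt d$. Call the result $D$. It writes the integer multipliers in signed unary.
4. Everyone sets $g_i\leftarrow g_i+D$ and $x\leftarrow y-\gamma D$.

Given $\Delta$, we have $\mathbb ED=\Delta$ and $\mathbb E|D|^2\le|\Delta|^2+s_k^2$. The message has at most $d(3+|\Delta|/s_k)$ bits.

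**Contraction.** Write
$$X=x-x^*,\qquad Y=y-x^*,\qquad G_j=g_j-\nabla\psi_j(x^*),\qquad p=G_i+\Delta .$$
Optimality of $x^*$ gives $X=(1+\gamma)Y+\gamma\bar G$, where $\bar G=\frac1n\sum_jG_j$. Since $\gamma\le\frac12$,
$$|Y|^2=|X|^2-2\gamma|Y|^2-|X-Y|^2-2\gamma\langle Y,\bar G\rangle\le(1-\gamma)|X|^2-2\gamma\langle Y,\bar G\rangle .$$
Take expectations over one iteration, marking updated values by $+$. Then
$$\mathbb E|X^+|^2\le(1-\gamma)|X|^2-2\gamma\,\mathbb E\langle Y,p\rangle+\gamma^2\big(\mathbb E|\Delta|^2+s_k^2\big),$$
$$\mathbb E\sum_j|G_j^+|^2\le\sum_j|G_j|^2+\mathbb E\big[2\langle p,\Delta\rangle-|\Delta|^2\big]+s_k^2 .$$
Cocoercivity of $\nabla\psi_i$ gives $\langle p,Y-2\gamma\Delta\rangle\ge|p|^2/\kappa$. So $\Psi=|X|^2+2\gamma^2\sum_j|G_j|^2$ satisfies
$$\mathbb E\Psi^+\le\Psi-\gamma|X|^2-\frac{2\gamma}\kappa\mathbb E|p|^2-\gamma^2\mathbb E|\Delta|^2+3\gamma^2s_k^2 .$$
Because $n\gamma\le1$ and $n\kappa\gamma^2\le1$,
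$$\frac{2\gamma}\kappa|p|^2+\frac{\gamma^2}2|\Delta|^2\ge\frac{n\gamma^3}4|G_i|^2 .$$
Therefore
$$\mathbb E\Psi^+\le(1-\gamma/8)\Psi-\frac{\gamma^2}2\mathbb E|\Delta|^2+3\gamma^2s_k^2 .$$

**Counting bits.** We have $|x^*|\le1$ and $|\nabla\psi_j(x^*)|\le\kappa$, so $\Psi_0\le3\kappa$. With $\mu_k=\mathbb E\Psi_k/(\kappa\beta^k)$, the last display becomes
$$\beta\mu_{k+1}\le\Big(\beta-\frac\gamma{16}\Big)\mu_k+\frac{3\gamma}{16}-\frac\gamma{32}\cdot\frac{\mathbb E|\Delta_k|^2}{s_k^2}.$$
Induction gives $\mu_k\le3$. Summing gives
$$\sum_{k<J}\frac{\mathbb E|\Delta_k|^2}{s_k^2}\le\frac{96}\gamma+6J .$$

Take $J=\lceil16\gamma^{-1}\log(18\kappa/\varepsilon^2)\rceil$. Then $\mathbb E|x_J-x^*|^2\le\varepsilon^2/6$, and the expected number of bits is $O(dJ)$. Abort if the number of bits exceeds six times this bound. By Markov's inequality, the protocol succeeds with probability at least $2/3$. Its cost is
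$$O(dJ)=O\big(d\,(n+\sqrt{n\kappa})\log(1/\varepsilon)\big).\qquad∎$$
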